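\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\bigskip}
\newenvironment{stmt}[1]{\bigskip\noindent{\bf #1.}\ \itshape}{\par\bigskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\c}{}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bh}{\bar h}
\newcommand{\bJ}{\bar J}
\newcommand{\bL}{\bar L}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Noether Currents in Compact Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Preface}

This paper proves that every continuous symmetry of a compact unitary
two-dimensional conformal field theory comes from a conserved current.
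The theory is given by Segal's axioms and may be irrational. The method
shares its use of real exponents with the treatment of non-holomorphic
fields in Rosellen's
\emph{OPE-Algebras}. Credits and citations are collected in
Appendix~\ref{biblio}.

\head{Terminology}
A statement is cited by the number of the subsection that contains it.
An operator is called \emph{skew} if it is skew-Hermitian.

\head{Notation}
The open unit disc is $\D$ and its boundary is $S^1$. Inner products are
antilinear in the first argument. The bars in $\bh$, $\bL_n$, and $\bJ$
mark anti-holomorphic data and do not denote conjugation.

\section{Introduction}

\head{Summary}
Section~\ref{overview} states the problem and the two main results.
Section~\ref{idea} explains the idea of the proof. Section~\ref{scope}
says what the results do not cover.

\subsection{Overview}\label{overview}

Noether's theorem attaches a conserved current to a continuous symmetry of
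a Lagrangian. For a quantum field theory that is given only by its fields
and amplitudes, the existence of the current is a long-standing problem.
Buchholz, Doplicher, and Longo construct local implementers of the
symmetry, but no current. Harlow and Ooguri state the existence of the
current as a conjecture. In two-dimensional conformal field theory it is
routinely assumed, for instance in the argument of Banks and Dixon that
string vacua have no continuous global symmetries.

The strongest general result that we know concerns chiral theories. Dong
and Griess conjectured in 2001 that the identity component of the
automorphism group of a rational vertex operator algebra is generated by
fields of weight one. Han proved this in 2026. The hypothesis of
rationality is essential there. We know of no proof for irrational
non-chiral theories.

We treat all compact unitary theories, with no assumption of rationality,
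cofiniteness, or finite generation. There are two main results. First,
every symmetry $g$ has a twisted sector: the torus amplitudes with $g$
inserted are traces over a Hilbert space in the crossed channel
(Theorem~\ref{sector}). This is usually postulated as part of the notion of
a symmetry.

Second, the symmetry group is a compact Lie group, and its Lie algebra
consists of the skew zero modes of fields of weights $(1,0)$ and $(0,1)$
(Theorem~\ref{noether}). In particular, a theory without currents has a
finite symmetry group.

\subsection{Non-Integral Exponents}\label{idea}

We describe the proof informally.

\bigskip

In the theory of OPE-algebras a field is a series in real powers of $z$
and $\bar z$. Terms with different exponents cannot cancel. So the pole
orders and the leading terms of an operator product expansion are well
defined even when they are not integers. The holomorphic fields are
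recovered inside this larger class.

Such exponents also appear when we leave the given theory and then return to it. Let
$g$ be a symmetry near the identity and let $\sigma(u)$ be the field of the
ground state of its twisted sector. If $ga=e^{2\pi i\alpha}a$, then the
pole orders $(h,\bh)$ of $\sigma(u)$ against $a$ satisfy
$h-\bh\equiv\pm\alpha$ modulo $\Z$. Thus $g$ can be read off from the
non-integral parts of the pole orders.

As $g$ tends to the identity, $\sigma(u)$ tends to the identity field. We
rescale the difference $\sigma(u)-\sigma(0)$ and pass to a limit. The
limit is a series in real powers of $u$ and $\bar u$. Translation
covariance forces its leading exponents to be $(1,0)$ and $(0,1)$. The
leading coefficients are the currents, and the monodromy of $\sigma$
becomes their period.

Three points need proof. The twisted sector must exist, the limit must lie
in the original state space, and the resulting current must have a non-zero
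charge. We obtain the first point from surfaces of genus two and higher,
and the other two from the trace formula for the twisted sector.

\subsection{Scope}\label{scope}

Genus zero data alone do not suffice. The Heisenberg vertex operator
algebra of rank two is unitary and has a rotation symmetry, but the zero
modes of its currents vanish on it.

Our theorems are consequences of the axioms in section~\ref{axioms} and
apply to any theory whose amplitudes satisfy them. The standard irrational
examples are the sigma models of flat tori. We say nothing about
non-unitary theories, theories that need a spin structure, or higher
dimensions.

\section{Conformal Field Theories}

\head{Summary}
In section~\ref{axioms} we give the axioms. In section~\ref{fields} we
define symmetries and charges. In section~\ref{twisted} we insert a
symmetry along a homology class.

\subsection{Surfaces and Amplitudes}\label{axioms}

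We define the notion of a \emph{compact unitary conformal field theory}.

\bigskip

A {\bf surface} is a compact Riemann surface, possibly closed or
disconnected, with a real-analytic parametrization of each boundary circle
by $S^1$. A circle is {\bf outgoing} if its parametrization agrees with the
boundary orientation, and {\bf incoming} otherwise. An outgoing circle can
be sewn to an incoming one. The {\bf reflection} $\Sigma^*$ has the
conjugate complex structure and the same parametrizations, so incoming and
outgoing circles are exchanged.

An {\bf anomaly} assigns to each surface a complex line $\cL(\Sigma)$,
functorially for isomorphisms. It comes with identifications
$\cL(\Sigma\sqcup\Sigma')=\cL(\Sigma)\otimes\cL(\Sigma')$ and
$\cL(\Sigma^*)=\overline{\cL(\Sigma)}$, and with an identification of the
lines of a surface before and after a sewing. These are compatible with
each other and independent of the order of the sewings. A
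{\bf normalization} of $\Sigma$ is a non-zero element of $\cL(\Sigma)$.
Normalizations are transported by sewing, cutting, and reflection.

\head{Definition}
Let $F=\bigoplus F_{h,\bh}$ be a unitary representation of two commuting
Virasoro algebras, graded by the eigenvalues of $L_0$ and $\bL_0$. Assume
that $h,\bh\geq0$, that $h-\bh\in\Z$, and that $F_{0,0}$ is spanned by a
unit vector $\Omega$. Let $H$ be the completion of $F$. A
{\bf compact unitary conformal field theory} on $F$ consists of an anomaly
and of a trace class operator $Z(\Sigma):H^{\otimes m}\to H^{\otimes n}$
for each normalized surface with $m$ incoming and $n$ outgoing circles.
This {\bf amplitude} is invariant under isomorphisms, linear in the
normalization, and subject to the following conditions.
\begin{enumerate}
\item[(i)] Disjoint union gives the tensor product and sewing gives the
partial trace.
\item[(ii)] $Z(\Sigma^*)=Z(\Sigma)^*$.
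\item[(iii)] The disc $\overline\D$ has a normalization with amplitude
$\Omega$.
\end{enumerate}
An {\bf incoming hole} in $\Sigma$ is made by removing $f(\D)$, where $f$
embeds a neighbourhood of $\overline\D$ holomorphically into the interior
of $\Sigma$. We normalize the new surface so that sewing in the disc of
(iii) gives back $\Sigma$. Outgoing holes are made in the same way with the
reflected disc. Let $A_f$ be the disc with the incoming hole $f$.
\begin{enumerate}
\item[(iv)] If $f(z)=\lambda z+u$, then
$Z(A_f)=e^{uL_{-1}+\bar u\bL_{-1}}\lambda^{L_0}\bar\lambda^{\bL_0}$ on $F$.
If $f(0)=0$ and $v\in F_{h,\bh}$ is primary, then
$Z(A_f)v=f'(0)^h\,\overline{f'(0)}{}^{\,\bh}\,v$.
\end{enumerate}

Condition (iv) is the part that we need of the usual requirement that
annuli integrate the Virasoro action. Put $D:=L_0+\bL_0$. Since $q^D$ is of
trace class for $0<q<1$, the spectrum of $D$ is discrete and of finite
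multiplicity. This is the meaning of the word compact.

To {\bf label} a circle by $a\in H$ means to insert $a$ if the circle is
incoming and to apply $\ip a{\cdot}$ if it is outgoing. The label $\Omega$
erases a hole. We fix such a theory for the rest of the paper.

\subsection{Symmetries and Charges}\label{fields}

We define \emph{symmetries} and \emph{charges} and prove that skew charges
generate symmetries.

\head{Definition}
A {\bf symmetry} is a unitary operator $g$ of $H$ such that
$g^{\otimes n}Z(\Sigma)=Z(\Sigma)g^{\otimes m}$ for every $\Sigma$.

\bigskip

Every surface is sewn from surfaces of genus zero, so it is enough to
require this in genus zero. By (iv) a symmetry preserves each $F_{h,\bh}$.
The symmetries form a closed subgroup $G$ of $\prod U(F_{h,\bh})$. Hence
$G$ is compact and metrizable in the strong operator topology.

For $0<|u|<1$, let $P$ be the disc with the small holes $z\mapsto u+rz$ and
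$z\mapsto\rho z$. For $v,a\in F$ we put
$$
Y(v,u)a:=Z(P)(r^{-D}v\otimes\rho^{-D}a).
$$
By (iv) this is independent of $r$ and $\rho$. Sewing an annulus
$z\mapsto\lambda z$ to the outer circle shows that, for homogeneous
$v,a,b$,
\begin{equation}\label{monomial}
\ip b{Y(v,u)a}=\text{const}\cdot
u^{h(b)-h(v)-h(a)}\,\bar u^{\bh(b)-\bh(v)-\bh(a)}.
\end{equation}
The {\bf zero mode} $o(v)$ is the operator of $F$ that preserves each
$F_{h,\bh}$ and has the constants in \eqref{monomial} as its matrix
coefficients there. A {\bf charge} is an operator $o(J)+o(\bJ)$ with
$J\in F_{1,0}$ and $\bJ\in F_{0,1}$. The vectors $J$ and $\bJ$ are called
{\bf currents}.

Unitarity gives $L_{-1}\Omega=\bL_{-1}\Omega=0$. It follows that currents
are primary and that $\bL_{-1}J=L_{-1}\bJ=0$. To {\bf insert} a current at
a point with local coordinate $z$, we make a hole of small radius $s$ there
and label it by the current divided by $s$. By (iv), the insertion of $J$
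times $dz$ and the insertion of $\bJ$ times $d\bar z$ do not depend on $s$
or on the coordinate.

\begin{stmt}{Lemma}
If $Q$ is a skew charge, then $e^{tQ}$ is a symmetry for every real $t$.
\end{stmt}

\begin{pf}
Label all circles of $\Sigma$ by vectors of $F$. Inserting $J$ at a
variable point gives a one-form on the interior of $\Sigma$. It is
holomorphic by (iv), because $\bL_{-1}J=0$. In particular
$\oint Y(J,u)\,du=2\pi i\,o(J)$ by \eqref{monomial}. Therefore the period
along a curve parallel to a boundary circle is obtained by letting
$2\pi i\,o(J)$ act at that circle.

By Stokes' theorem, the sum of the actions of $o(J)$ at the outgoing
circles equals the sum of its actions at the incoming circles. The same
holds for $o(\bJ)$. Since charges preserve the finite-dimensional spaces
$F_{h,\bh}$, this identity can be exponentiated.
\end{pf}

\subsection{Twisted Amplitudes}\label{twisted}

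We define \emph{twisted amplitudes} and prove that they depend only on a
homology class.

\bigskip

Let $g\in G$. Let $\gamma$ be a {\bf multicurve} in $\Sigma$, that is, a
union of $k$ disjoint oriented simple closed curves in the interior. Assume
first that they are analytic, and parametrize them analytically and
positively. Cutting along $\gamma$ gives a surface $\Sigma_\gamma$ with $k$
new outgoing and $k$ new incoming circles. Apply $g$ at each new outgoing
circle of $Z(\Sigma_\gamma)$ and take the partial trace over the $k$ pairs.
We denote the result by $Z_g(\Sigma,\gamma)$.

\begin{stmt}{Lemma}
The operator $Z_g(\Sigma,\gamma)$ depends only on the class of $\gamma$ in
$H_1(\Sigma,\Z)$. It is compatible with disjoint union and sewing, and it
is continuous in $g$. Adding the class of an incoming circle to $\gamma$
composes it with $g$ at that circle. Moreover,
$Z_g(\Sigma,\gamma)^*=Z_g(\Sigma^*,-\gamma)$.
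\end{stmt}

\begin{pf}
Suppose that $\gamma$ and $\gamma'$ are disjoint and that $\gamma'-\gamma$
is the oriented boundary of a subsurface $S$. Cut along both. The
intertwining relation for $Z(S)$ moves the factors $g$ from $\gamma'$ to
$\gamma$, so the two twisted amplitudes agree. In particular, $\gamma$ may
be replaced by a parallel copy with any positive parametrization. Two
multicurves that are $C^1$-close to the same smooth one have a common
parallel copy. So $Z_g$ extends to smooth multicurves by approximation and
is invariant under isotopy.

Every smooth multicurve is the preimage of a regular value of a smooth map
$\varphi:\Sigma\to S^1$ that equals $-1$ on the boundary. The preimages of
two regular values other than $-1$ bound a subsurface. Thus the amplitude
depends only on $\varphi$. By Sard's theorem and isotopy invariance it is
locally constant along a smooth homotopy of $\varphi$ relative to the
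boundary. By Poincar\'e duality the homotopy classes of such maps are the
elements of $H_1(\Sigma,\Z)$. This proves the first claim.

The next three claims follow from the definition. For continuity we use
that $Z(\Sigma_\gamma)$ is of trace class. The rule for an incoming circle
follows by cutting off a collar.

By (ii) we have $Z_g(\Sigma,\gamma)^*=Z_{g^{-1}}(\Sigma^*,\gamma)$. The
annulus between a curve and an oppositely oriented parallel copy has two
incoming or two outgoing circles, and its amplitude is invariant under
$g\otimes g$. So $g^{-1}$ on the curve may be replaced by $g$ on the copy.
\end{pf}

\section{Twisted Sectors}

\head{Summary}
In section~\ref{bands} we define an algebra $\cE$ and a trace $\tau_g$ on
it. In section~\ref{positivity} we prove that $\tau_g$ is reflection
positive. In section~\ref{sector} we deduce that $\tau_g$ is the character
of a representation.

\head{Conventions}
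Throughout this section $g$ is a symmetry.

\subsection{The Algebra of Bands}\label{bands}

We define \emph{bands} and record the relations among the simplest ones.

\head{Definition}
A {\bf band} is the Riemann sphere with finitely many disjoint holes given
by M\"obius maps, together with the following data. One incoming hole is
distinguished as the {\bf entrance} and one outgoing hole as the
{\bf exit}. Every other hole is labelled by a vector of $H$. A path is
given, up to homology, from the point $1$ of the entrance to the point $1$
of the exit.

\bigskip

We normalize the sphere so that its amplitude is one. Inserting the labels
of a band $X$ gives a trace class operator $Z(X)$ of $H$. The product $XX'$
is formed by sewing the exit of $X'$ to the entrance of $X$ and joining the
paths. The reflection $X^*$ carries the reversed path. Both operations
respect the normalization, as one sees by labelling every circle by
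$\Omega$.

Let $\cE$ be the $*$-algebra with the isomorphism classes of bands as a
basis. Then $Z$ is a $*$-representation of $\cE$ on $H$. Splitting off a
collar shows that every band is a product of two bands.

Sew the exit of a band $X$ to its entrance. The path becomes a cycle. We
denote by $\tau_g(X)\in\C$ the twisted amplitude of this cycle with all
labels inserted. By Lemma~\ref{twisted}, $\tau_g(X)$ is continuous in $g$
and
$$
\tau_g(XX')=\tau_g(X'X),\qquad
\tau_g(X^*)=\overline{\tau_g(X)},\qquad
\tau_1(X)=\tr Z(X).
$$

For $r>0$ and $r+|u|<1$, let $A_{r,u}$ be the disc with the entrance
$z\mapsto rz+u$. Its path is obtained from the segment $[r,1]$ by
continuous deformation from $u=0$. For $0<|\lambda|<1$, let $A_\lambda$ be
the disc with the entrance $z\mapsto\lambda z$ and some path. For positive
$\lambda$ we take $A_\lambda:=A_{\lambda,0}$. Then
\begin{equation}\label{affine}
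A_{r,u}A_{r',u'}=A_{rr',u+ru'},\qquad
A_\lambda A_{r,u}=A_{r,\lambda u}A_\lambda,\qquad
A_\lambda^*A_\lambda=A_{|\lambda|^2}.
\end{equation}
In the first two identities the paths agree for $u=u'=0$, and hence in
general by continuity. We put $T:=A_{1/2}$.

\begin{stmt}{Remark}
The space $Z(\cE)\Omega$ contains $F$. If $v\in H$ is non-zero, then the
closure of $Z(\cE)v$ contains $\Omega$.
\end{stmt}

\begin{pf}
For $a\in F$, label the hole $z\mapsto z/4$ of the disc by $4^Da$ and put
the entrance elsewhere. This band maps $\Omega$ to $a$. Now choose $X$ with
$\ip{Z(X)\Omega}v\neq0$. Then $Z(T^kX^*)v$ tends to a non-zero multiple of
$\Omega$.
\end{pf}

\subsection{Reflection Positivity}\label{positivity}

We prove that $\tau_g$ is positive by diverting the twisting curve through
thin handles.

\bigskip

A {\bf $k$-band} is a disjoint union of $k$ bands, with a numbering of the
entrances and an independent numbering of the exits. For $k$-bands $M$ and
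$M'$, sew $M'$ to $M^*$ along all $2k$ distinguished circles according to
the numberings. The paths form a cycle. We denote its twisted amplitude by
$\tau_g(M^*M')$.

\begin{stmt}{Proposition}
For any $k$-bands $M_1,\dots,M_N$, the matrix $(\tau_g(M_i^*M_j))$ is
positive semidefinite.
\end{stmt}

\begin{pf}
Choose $r<1$ such that all entrances and exits have disjoint collars $A_r$.
We may assume that the paths cross the collars radially. The surface
$\Sigma_{ij}$ that defines $\tau_g(M_i^*M_j)$ contains $2k$ necks, each
made of a collar and its reflection. Let $C$ be the union of the two necks
at the $l$-th entrance and the $l$-th exit. It does not depend on $i,j,l$.
It carries an anti-holomorphic involution that fixes its two central
circles.

Choose local coordinates $\zeta$ and $\zeta'$ at the points $1$ of these
two circles. We require that their ranges contain $\overline\D$, that the
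involution is complex conjugation, that $M_j$ lies in the upper half plane,
and that the path is the imaginary axis. Make the two unit discs into an
incoming and an outgoing hole. For $0<q<1$, join the holes by the annulus
$A_q$ according to
$$
\zeta\zeta'=-q.
$$
Call the result $C_q$. Doing this for every $l$ turns $\Sigma_{ij}$ into a
surface $\Sigma_{ij}^q$.

The original cycle crosses each removed disc along a diameter. Replace
these diameters by the half circles $\operatorname{Re}\zeta\geq0$ and
$\operatorname{Re}\zeta'\leq0$. This gives a cycle $\gamma_{ij}$ in the
surface with holes, independent of $q$. As $q\to0$, the operator
$Z(A_q)=q^D$ tends in norm to the projection onto $\Omega$. Hence
\begin{equation}\label{pinch}
\tau_g(M_i^*M_j)=\lim_{q\to0}Z_g(\Sigma_{ij}^q,\gamma_{ij}).
\end{equation}

The involution extends to $C_q$ by $\zeta\mapsto\bar\zeta$. Its fixed set
is an analytic circle. The map $\zeta\mapsto-q/\zeta$ preserves the upper
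half plane. So this circle divides $C_q$ into a half $W_q$ on the side of
$M_j$ and the mirror image of $W_q$. Parametrize it as an outgoing circle
of $W_q$ and normalize $W_q$ arbitrarily. Then $C_q$ is sewn from $W_q$ and
$W_q^*$, up to a factor $\kappa_q\neq0$ in the normalization. This factor
does not depend on $g,i,j,l$.

Let $N_j$ be obtained from $M_j$ by replacing the collars with $k$ copies
of $W_q$. The paths of $M_j$, closed up by the segments
$\zeta\in i[q,1]$, form a cycle $\gamma_j$ in $N_j$. The surface
$\Sigma_{ij}^q$ is sewn from $N_j$ and $N_i^*$. In it, the cycles
$\gamma_{ij}$ and $\gamma_j-\gamma_i$ differ by the boundaries of the half
annuli $\{q\leq|\zeta|\leq1,\ \operatorname{Re}\zeta\geq0\}$.
Lemma~\ref{twisted} now gives
$$
Z_g(\Sigma_{ij}^q,\gamma_{ij})=\kappa_q^k\,\ip{\psi_i}{\psi_j},
\qquad
\psi_j:=Z_g(N_j,\gamma_j)\in H^{\otimes k}.
$$

Apply this with $g=1$, $k=1$, and the single band $A_{r^3}$. The limit
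\eqref{pinch} is then $\tr r^{6D}>0$, so $\kappa_q/|\kappa_q|\to1$. Thus in
general $(\tau_g(M_i^*M_j))$ is the limit of the positive semidefinite
matrices $(|\kappa_q|^k\ip{\psi_i}{\psi_j})$.
\end{pf}

\subsection{Existence of Twisted Sectors}\label{sector}

We prove that $\tau_g$ is the trace in a Hilbert space, the
\emph{twisted sector} of $g$.

\bigskip

We use the following structure theorem of Ambrose. Let $\mathcal A$ be a
Hilbert space that is a $*$-algebra with isometric involution. Assume that
$$
\|xy\|\leq\|x\|\,\|y\|,\qquad \ip{xy}z=\ip y{x^*z}=\ip x{zy^*},
$$
and that the products span a dense subspace. Then $\mathcal A$ is a Hilbert
direct sum of ideals. Each of them is $*$-isomorphic to the algebra of
Hilbert--Schmidt operators on a Hilbert space $K_j$, with inner product
$m_j\tr(x^*y)$ for a real number $m_j\geq1$.

\begin{stmt}{Theorem}
For every symmetry $g$ there are a non-zero Hilbert space $H_g$ and a
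$*$-representation $\pi_g$ of $\cE$ on $H_g$ by trace class operators such
that $\tau_g=\tr\circ\,\pi_g$. If $0<q<1$ and
$\log q\,\log\tilde q=4\pi^2$, then
$$
\frac{\tr_{H_g}\pi_g(A_q)}{\tr_Hq^D}
=\frac{\tr_Hg\,\tilde q^D}{\tr_H\tilde q^D}.
$$
\end{stmt}

\begin{pf}
By Proposition~\ref{positivity}, $\ip X{X'}:=\tau_g(X^*X')$ is a
semidefinite inner product on $\cE$. We extend disjoint union multilinearly
to $\cE$. Let $M=X\sqcup X'$, and let $M'$ be $M$ with the numbers of the
exits exchanged. Then
$$
\tau_g(M^*M)=\tau_g(M'^*M')=\|X\|^2\|X'\|^2,\qquad
\tau_g(M^*M')=\|X'^*X\|^2.
$$
The Cauchy--Schwarz inequality gives $\|X'^*X\|\leq\|X'\|\,\|X\|$. The
other hypotheses of Ambrose's theorem follow from the trace property and
from the fact that every band is a product. So the theorem applies to the
separated completion $\mathcal A$ of $\cE$.

We show that $m_j$ is an integer. For a permutation $s$ of $k$ letters, let
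$M_s$ be the union of $k$ copies of $X$ with the exits renumbered by $s$.
Proposition~\ref{positivity}, applied to
$\sum_s\operatorname{sgn}(s)M_s$, gives
$$
\sum_s\operatorname{sgn}(s)\prod_{\text{cycles $c$ of $s$}}
\tau_g\big((X^*X)^{|c|}\big)\geq0.
$$
Each factor is the squared norm of an alternating product of $X$ and $X^*$.
So the inequality extends by continuity to all $X\in\mathcal A$. For a
projection of rank one on $K_j$ it reads
$m_j(m_j-1)\cdots(m_j-k+1)\geq0$. Since $k$ is arbitrary, $m_j$ is an
integer.

Put $H_g:=\bigoplus_jK_j^{\oplus m_j}$. Then
$\tau_g(X^*X')=\tr\pi_g(X)^*\pi_g(X')$. Every band is a product, so its
image is of trace class and $\tau_g=\tr\circ\,\pi_g$.

Closing up $A_q$ gives the torus $\C^\times/q^{\Z}$, with the positive real
axis as the cycle. The map
\begin{equation}\label{cross}
w=\exp\big(2\pi i\log z/|\log q|\big),\qquad 0\leq\arg z\leq2\pi,
\end{equation}
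identifies the torus, cut along this cycle, with $A_{\tilde q}$. The
normalizations differ by a factor that is independent of $g$. This proves
the formula. Its right-hand side tends to $1$ as $\tilde q\to0$, so
$H_g\neq0$.
\end{pf}

If $\tau_g(X'X)=0$ for all $X'\in\cE$, then $\pi_g(X)=0$. Therefore the
rules for twisted amplitudes pass to $\pi_g$. We shall use the following
ones.
\begin{enumerate}
\item[(a)] The operator $\pi_g(X)$ is linear in incoming labels and
antilinear in outgoing labels. It is bounded in each label, because
$\|\pi_g(X)\|^2\leq\tau_g(X^*X)$. The label $\Omega$ erases a hole.
\item[(b)] Sewing a band $X'$ with its entrance labelled by $a$ into an
incoming hole, and forgetting the path of $X'$, has the same effect as the
label $Z(X')a$.
\item[(c)] Subtracting from the path the circle of an incoming hole with
label $a$ has the same effect as the label $g^{-1}a$.
\end{enumerate}

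\section{Currents}

\head{Summary}
In sections~\ref{vacuum} and \ref{limit} we show that twisted sectors
converge to $H$ when the symmetry tends to the identity. In
section~\ref{moving} we move the twist field. In section~\ref{leading} we
obtain a current as a leading term. In sections~\ref{period} and
\ref{nonzero} we compute its charge and show that it is not zero. In
section~\ref{noether} we prove Noether's theorem.

\head{Conventions}
Until section~\ref{noether} we fix symmetries $g_n\neq1$ that converge to
$1$. We write $H_n,\pi_n,\tau_n$ for $H_{g_n},\pi_{g_n},\tau_{g_n}$ and
discard finitely many $n$ when convenient. For $X\in\cE$ we have
$\tau_n(X)\to\tr Z(X)$. In particular, the norms $\|\pi_n(X)\|$ are
bounded in $n$.

\subsection{The Twisted Vacuum}\label{vacuum}

We prove that the ground state of $H_n$ is unique and behaves like
$\Omega$.

\begin{stmt}{Proposition}
The largest eigenvalue $x_n$ of the positive operator $\pi_n(T)$ tends to
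$1$ and is simple for large $n$. If $\sigma_n$ is a corresponding unit
eigenvector, then for every $X\in\cE$
$$
\ip{\sigma_n}{\pi_n(X)\sigma_n}\longrightarrow\ip\Omega{Z(X)\Omega}.
$$
\end{stmt}

\begin{pf}
Put $\eta_k:=\tr2^{-kD}-1$, so that $\eta_k\to0$. For each $k$ we have
$\tr\pi_n(T)^k\to1+\eta_k$ and
$$
x_n^k\leq\tr\pi_n(T)^k\leq x_n^{k-1}\tr\pi_n(T).
$$
Letting first $n$ and then $k$ tend to infinity gives $x_n\to1$.

Let $P_n$ be the projection onto $\sigma_n$. The positive operator
$\pi_n(T)^k-x_n^kP_n$ has trace tending to $\eta_k$. Taking $k$ with
$\eta_k<1$ shows that $x_n$ is eventually simple. Moreover,
$$
\limsup_n\big|\tr Z(X)2^{-kD}-\ip{\sigma_n}{\pi_n(X)\sigma_n}\big|
\leq\eta_k\,\sup_n\|\pi_n(X)\|.
$$
Now let $k\to\infty$.
\end{pf}

By \eqref{affine}, $A_\lambda$ commutes with $T$. Hence
$\pi_n(A_\lambda)\sigma_n=\chi_n(\lambda)\sigma_n$ for a scalar
$\chi_n(\lambda)$, and $\chi_n(\lambda)\to1$ by the Proposition. The
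function $\chi_n$ is multiplicative on $(0,1)$. It satisfies
$\chi_n(1/2)=x_n$ and $|\chi_n(\lambda)|^2=\chi_n(|\lambda|^2)$. So it has
no zeros.

\subsection{The Limit Representation}\label{limit}

We prove that no extra states appear in the limit.

\bigskip

Fix a free ultrafilter on the positive integers. From now on $\lim_n$ is
taken along it. Let $\cK$ be the ultraproduct of the Hilbert spaces $H_n$.
It consists of the bounded sequences modulo those whose norms have limit
zero. The $\pi_n$ define a $*$-representation $\pi$ on $\cK$, and the
$\sigma_n$ define a unit vector $\sigma$.

\begin{stmt}{Proposition}
There is an isometric embedding $H\subset\cK$ with $\Omega=\sigma$ such
that $\pi(X)$ equals $Z(X)$ on $H$ and vanishes on $H^\perp$, for every
$X\in\cE$.
\end{stmt}

\begin{pf}
By Proposition~\ref{vacuum} and Remark~\ref{bands}, the map
$Z(X)\Omega\mapsto\pi(X)\sigma$ extends to an isometric intertwiner from
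$H$ to $\cK$. Taking $X=T$ shows that it maps $\Omega$ to $\sigma$.

A finite orthonormal family $(e_i)$ in $\cK$ is represented by families in
$H_n$ whose Gram matrices tend to the identity. Therefore
$$
\sum_i\|\pi(X)e_i\|^2\leq\lim_n\tr\pi_n(X^*X)=\tr Z(X)^*Z(X).
$$
An orthonormal basis of $H$ already exhausts the right-hand side. So
$\pi(X)$ vanishes on $H^\perp$.
\end{pf}

\subsection{Moving the Twist Field}\label{moving}

We compute the monodromy of the twisted vacuum and prove that it is not
translation invariant.

\bigskip

Call a band $X$ {\bf planar} if it is given as the closed unit disc with
holes, the unit circle being outgoing, and its entrance has the form
$z\mapsto u_0+r_0z$ with $r_0>0$. Let $U$ be the interior of $X$ with the
entrance filled in. For a point $u$ of the universal cover of $(U,u_0)$ and
small $r>0$, let $X(u,r)$ be the band with the entrance moved to
$z\mapsto u+rz$. Its path is transported continuously. We have
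\begin{equation}\label{move}
X(u,r)A_{r',u'}=X(u+ru',rr').
\end{equation}
Hence the vector
$$
\Xi_n(u):=\chi_n(r)^{-1}\pi_n(X(u,r))\sigma_n
$$
does not depend on $r$. For $X=A_r$ we denote it by $\xi_n(u)$. Thus
$\xi_n(u)=\chi_n(r)^{-1}\pi_n(A_{r,u})\sigma_n$ for $|u|<1$, and
$\xi_n(0)=\sigma_n$. The second identity in \eqref{affine} gives
\begin{equation}\label{scale}
\xi_n(\lambda u)-\sigma_n
=\chi_n(\lambda)^{-1}\pi_n(A_\lambda)\big(\xi_n(u)-\sigma_n\big).
\end{equation}

\begin{stmt}{Lemma}
Let $X$ be a planar band.
\begin{enumerate}
\item[\rm(i)] If $X(u,r)$ is defined and $|u'|<1$, then
$$
\Xi_n(u+ru')-\Xi_n(u)
=\chi_n(r)^{-1}\pi_n(X(u,r))\big(\xi_n(u')-\sigma_n\big).
$$
\item[\rm(ii)] Let $\ell$ be a loop in $U$ based at $u_0$ that winds once
around an incoming hole with label $a$ and has winding number zero around
all other holes. Continuing $\Xi_n$ along $\ell$ replaces $a$ by
$g_n^{-1}a$.
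\end{enumerate}
\end{stmt}

\begin{pf}
Part (i) follows from \eqref{move}.

The class of the path is determined by the variations of $\arg(z-p)$ along
it, for one point $p$ in each bounded hole. For $p$ in a fixed hole,
transport along $\ell$ changes this variation by $-2\pi$ times the winding
number of $\ell$ around $p$. For the moving centre $p=u$ it does not
change. Indeed, the path always starts at $u+r$, and $\ell$ does not wind
around its end point. So the path changes by minus the circle labelled $a$.
Now apply rule (c) of section~\ref{sector}.
\end{pf}

We define
$$
\ep_n:=\|\xi_n(1/2)-\sigma_n\|.
$$

\begin{stmt}{Proposition}
We have $\ep_n>0$.
\end{stmt}

\begin{pf}
Suppose that $\ep_n=0$. Then $\xi_n(u)=\sigma_n$ for $|u|<1/2$ by
\eqref{scale}. By part (i) of the Lemma, $\Xi_n$ is constant for every
planar band.

Let $X_w$ be the band $A_{1/8,1/4}$ with the additional hole
$z\mapsto-1/2+z/8$ labelled by $w\in H$. The linear functional
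$\varphi(w):=\ip{\sigma_n}{\pi_n(X_w)\sigma_n}$ is bounded, and
$\varphi(\Omega)=\chi_n(1/8)\neq0$. Sew an arbitrary band $X'$ into the
additional hole and label its entrance by $a$. The result is a planar band.
Part (ii) of the Lemma and rule (b) give
$$
\varphi\big(Z(X')(g_n^{-1}a-a)\big)=0.
$$
Since $g_n\neq1$, we can choose $a$ with $g_n^{-1}a\neq a$. Then
Remark~\ref{bands} implies $\varphi(\Omega)=0$, a contradiction.
\end{pf}

\subsection{The Leading Term}\label{leading}

We expand the rescaled twist field in real powers and prove that its
leading term is a current.

\bigskip

For $|u|\leq1/2$ we put $\beta_n(u):=(\xi_n(u)-\sigma_n)/\ep_n$. The
sequence $\beta_n(1/2)$ defines a unit vector $\beta(1/2)$ of $\cK$. By
\eqref{scale}, the sequence $\beta_n(u)$ is bounded for $0<|u|<1/2$ and
defines the vector $\beta(u)=\pi(A_{2u})\beta(1/2)$. By
Proposition~\ref{limit} this vector lies in $H$ and has a norm convergent
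expansion
\begin{equation}\label{expansion}
\beta(u)=\sum_{h,\bh}u^h\,\bar u^{\bh}\,\beta_{h,\bh},
\qquad\beta_{h,\bh}\in F_{h,\bh}.
\end{equation}

\begin{stmt}{Proposition}
There are $J\in F_{1,0}$ and $\bJ\in F_{0,1}$, not both zero, such that
$$
\beta(u)=uJ+\bar u\bJ+o(|u|)\qquad\text{as }u\to0.
$$
\end{stmt}

\begin{pf}
Lemma~\ref{moving}\,(i) for $\xi_n$ with $r=1/2$ gives in the limit
\begin{equation}\label{cocycle}
\beta(u+v)=\beta(u)+Z(A_{1/2,u})\,\beta(2v)
\end{equation}
for $|u|<1/2$, $|v|<1/4$, and $|u+v|\leq1/2$. For $u=1/3$ and $v=1/6$ the
left-hand side is a unit vector. So $\beta(1/3)\neq0$, and the series
\eqref{expansion} is not zero.

Let $d$ be the least value of $h+\bh$ with $\beta_{h,\bh}\neq0$, and let
$\beta^d(u)$ be the sum of the corresponding terms. By axiom (iv),
$Z(A_{1/2,u})$ acts on each eigenspace of $D$ as $2^{-D}$, up to terms in
higher eigenspaces. Therefore \eqref{cocycle} implies
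$$
\beta^d(u+v)=\beta^d(u)+\beta^d(v)
$$
for small $u$ and $v$. Taking $u=v$ gives $2^d=2$, so $d=1$.

The possible weights are then $(1,0)$, $(0,1)$, and $(1/2,1/2)$. The last
one does not occur, because $|u|$ is not additive. Put $J:=\beta_{1,0}$ and
$\bJ:=\beta_{0,1}$. The remaining terms are $o(|u|)$, because the spectrum
of $D$ is discrete.
\end{pf}

\subsection{Monodromy and Period}\label{period}

We prove that the direction in which $g_n$ approaches the identity is a
charge.

\begin{stmt}{Proposition}
On each space $F_{h,\bh}$ we have
$$
\lim_n\frac{g_n-1}{\ep_n}=2\pi i\,\big(o(\bJ)-o(J)\big).
$$
\end{stmt}

\begin{pf}
Let $a,b\in F_{h,\bh}$. Consider the following planar band $X$. The unit
circle is labelled by $b$ and the hole $z\mapsto z/8$ by $a$. The entrance
is $z\mapsto1/4+z/16$. The exit is a hole of radius $1/8$ around $-3/4$.
The path is fixed arbitrarily. Put
$\Phi_n(b,a):=\ip{\sigma_n}{\Xi_n(1/4)}$. By Proposition~\ref{vacuum},
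these sesquilinear forms on the finite-dimensional space $F_{h,\bh}$
converge to $8^{-h-\bh}\ip ba$.

Any point $u$ of the universal cover can be reached from $1/4$ by finitely
many steps as in Lemma~\ref{moving}\,(i), with $|u'|<1/2$. So the limit
$$
\Theta(u):=\lim_n\ep_n^{-1}\ip{\sigma_n}{\Xi_n(u)-\Xi_n(1/4)}
$$
is finite, and
$$
\Theta(u+ru')-\Theta(u)=\ip\Omega{Z(X(u,r))\,\beta(u')}.
$$
The vector $\Omega$ erases the exit. By Proposition~\ref{leading} and
\eqref{monomial}, $\Theta$ is differentiable with
$$
d\Theta=8^{-h-\bh}\Big(\ip b{o(J)a}\,\frac{du}u
+\ip b{o(\bJ)a}\,\frac{d\bar u}{\bar u}\Big).
$$
Integrate over the circle $|u|=1/4$. By Lemma~\ref{moving}\,(ii) we obtain
$$
\lim_n\Phi_n\big(b,\ep_n^{-1}(g_n^{-1}-1)a\big)
=2\pi i\,8^{-h-\bh}\,\ip b{(o(J)-o(\bJ))a}.
$$
The limit of the forms $\Phi_n$ is non-degenerate. Hence
$\ep_n^{-1}(g_n^{-1}-1)$ has the limit $2\pi i(o(J)-o(\bJ))$. Finally,
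$g_n-1=-g_n(g_n^{-1}-1)$.
\end{pf}

\subsection{Non-Vanishing of the Charge}\label{nonzero}

We prove that the charge just found is not zero by computing a torus
one-point function in both channels.

\begin{stmt}{Proposition}
We have $o(J)\neq o(\bJ)$.
\end{stmt}

\begin{pf}
Suppose that $o(J)=o(\bJ)$. Let $B$ be the band $A_{1/8}$ with the
additional hole $z\mapsto-1/2+z/8$ labelled by $I:=J+\bJ$. We claim that
\begin{equation}\label{vanish}
\tau_n(A_{1/4,u}^*\,B\,T^k)=0
\qquad\text{for $0\leq u<1/2$ and $k\geq1$}.
\end{equation}

The band $A_{r,u}^*$ is the disc with the entrance $z\mapsto rz/(1-uz)$ and
a path on the positive real axis. So the band in \eqref{vanish} is the disc
with an entrance $\theta(z)=qz/(1-u'z)$, where $q>0$, $u'\geq0$, and
$q+u'<1$. Its path lies on the positive real axis. Its labelled hole is
centred on the negative real axis and is given by a real M\"obius map.

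The real coordinate $y=z/(1-u'z/(1-q))$ turns $\theta$ into $y\mapsto qy$.
Thus closing up gives the torus $\C^\times/q^{\Z}$, with the positive real
axis as the cycle. A real multiple of $I$ is inserted at a negative point.
Cut along the cycle and apply the map \eqref{cross} to $y$. At the point of
insertion, $dw/dy$ is a real multiple of $iw$. So the twisted amplitude is
a multiple of
$$
\tr_H\Big(g_n\big(wY(J,w)-\bar wY(\bJ,w)\big)\tilde q^D\Big)
=\sum_{h,\bh}\tilde q^{\,h+\bh}\,
\tr_{F_{h,\bh}}g_n\big(o(J)-o(\bJ)\big)=0.
$$
This proves \eqref{vanish}.

For fixed $n$, the operator $x_n^{-k}\pi_n(T)^k$ tends in norm to the
projection onto $\sigma_n$. So \eqref{vanish} gives
$\ip{\xi_n(u)}{\pi_n(B)\sigma_n}=0$ for $0\leq u<1/2$. Subtract the case
$u=0$, divide by $\ep_n$, and take the limit. We get
$\ip{\beta(u)}{Z(B)\Omega}=0$.

For real $u$ we have $\beta(u)=uI+o(u)$. Therefore
$\ip I{Z(B)\Omega}=0$. On the other hand, $Z(B)\Omega=Z(A_{1/8,-1/2})I$
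equals $I/8$ plus terms of higher weight. Hence $I=0$, contrary to
Proposition~\ref{leading}.
\end{pf}

\subsection{Noether's Theorem}\label{noether}

We determine the identity component of the symmetry group.

\begin{stmt}{Theorem}
Let $G$ be the symmetry group of a compact unitary conformal field theory.
\begin{enumerate}
\item[\rm(i)] The group $G$ acts faithfully on
$F^E:=\bigoplus_{h+\bh\leq E}F_{h,\bh}$ for some $E$. In particular, it is
a compact Lie group.
\item[\rm(ii)] The Lie algebra of $G$ is the space of skew charges. Thus
the generator of any one-parameter group of symmetries has the form
$o(J)+o(\bJ)$ with $J\in F_{1,0}$ and $\bJ\in F_{0,1}$.
\item[\rm(iii)] We have $\dim G\leq\dim F_{1,0}+\dim F_{0,1}$. If the
theory has no non-zero currents, then $G$ is finite.
\end{enumerate}
\end{stmt}

\begin{pf}
Propositions~\ref{period} and \ref{nonzero} show the following. For any
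symmetries $g_n\neq1$ that converge to $1$, there are numbers $\ep_n>0$
such that $(g_n-1)/\ep_n$ has a non-zero charge $Q$ as its limit along the
ultrafilter.

(i) The charges form a finite-dimensional space. Choose $E$ such that no
non-zero charge vanishes on $F^E$. Let $N$ be the kernel of the action of
$G$ on $F^E$. A sequence in $N\setminus\{1\}$ that converges to $1$ would
give a non-zero charge that vanishes on $F^E$. So the compact metrizable
group $N$ is discrete, and hence finite. Increasing $E$ makes it trivial.
Then $G$ is a closed subgroup of $U(F^E)$.

(ii) Let $t\mapsto e^{t\delta}$ be a non-trivial one-parameter subgroup.
The operator $\delta$ is skew on each $F_{h,\bh}$. Put
$g_n:=e^{\delta/n}$. Then $n(g_n-1)$ tends to $\delta\neq0$, while
$(g_n-1)/\ep_n$ has the limit $Q\neq0$. So $\delta$ is a positive multiple
of $Q$. The opposite inclusion is Lemma~\ref{fields}.

(iii) Skew operators that are linearly independent over the real numbers
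are linearly independent over $\C$. This gives the inequality. A compact
Lie group of dimension zero is finite.
\end{pf}

\appendix
\section{Bibliographical Notes}\label{biblio}

\head{Section~\ref{overview}}
Local implementers of a symmetry were constructed from the split property
by Buchholz, Doplicher, and Longo \cite{BDL}. Carpi \cite{C} recovered the
currents from them in some chiral models. For the conjectural status of
Noether's theorem and for its obstructions, see Harlow and Ooguri
\cite{HO} and Benedetti, Casini, and Mag\'an \cite{BCM}. The application to
string vacua is due to Banks and Dixon \cite{BD}.

Dong and Griess \cite{DG} proved that the automorphism group of a finitely
generated vertex operator algebra is algebraic, and they made the
conjecture on its identity component. Han \cite{H1} shows that all
derivations of a simple rational vertex operator algebra of CFT type are
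inner. In \cite{H2} he treats the $C_2$-cofinite rational case.
Theorem~\ref{noether} reaches irrational and non-chiral theories. It does
not contain Han's results, which need neither unitarity nor amplitudes of
higher genus.

\head{Section~\ref{idea}}
Fields with real exponents in $z$ and $\bar z$ were introduced into vertex
algebra theory by Kapustin and Orlov \cite{KO}. Rosellen \cite{R} developed
their calculus, with reduced operator product expansions, pole orders, and
leading terms. The proof of Proposition~\ref{leading} resembles
his argument that translation covariance determines the lowest exponent
of a field applied to the vacuum. We do not assume his finiteness condition
on operator products, and we do not use his results as lemmas.

That a current is the derivative of a family of twist fields is folklore in
physics. See Thorngren and Wang \cite{TW}, and see Komatsu, Kusuki,
Meineri, and Ooguri \cite{KKMO} for an analogous argument about marginal
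operators. In those arguments the defects are taken as given.

\head{Section~\ref{axioms}}
The axioms are those of Segal \cite{S} for a unitary theory with a unique
vacuum. See also Gaw\c edzki \cite{G}. Both discuss the toroidal models.

\head{Sections~\ref{positivity} and \ref{sector}}
For automorphisms of finite order of simple rational $C_2$-cofinite vertex
operator algebras, Dong, Li, and Mason \cite{DLM} deduced the existence of
twisted modules from modular invariance. The thin handles in
Proposition~\ref{positivity} play the role of the split property in
\cite{BDL}.

The use of several copies in reflection positivity, to bound a trace and to
make it integral, is known. Colafranceschi, Dong, Marolf, and Wang
\cite{CDMW} use it for gravitational path integrals. The argument with
antisymmetrizers goes back to Doplicher, Haag, and Roberts \cite{DHR}. The
structure theorem is due to Ambrose \cite{A}.

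\head{Section~\ref{leading}}
Rescaling almost invariant vectors to obtain a cocycle in a limit is a
standard device in the theory of property (T). See Shalom \cite{Sh}.

\end{document}
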